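\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2.7cm]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{notation}[theorem]{Notation}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
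\newcommand{\sV}{\mathscr{V}}
\newcommand{\sD}{\mathscr{D}}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\nnorm}[1]{{\vert\kern-0.25ex\vert\kern-0.25ex\vert #1\vert\kern-0.25ex\vert\kern-0.25ex\vert}}
\newcommand{\pscal}[1]{\langle #1\rangle}
\let\Re\relax
\let\Im\relax
\DeclareMathOperator{\Re}{Re}
\DeclareMathOperator{\Im}{Im}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\supp}{supp}

\title[The inverse problem of TDDFT with point nuclei]{The inverse problem of time-dependent density functional theory on the torus: point nuclei, a one-to-one map, and blow-up}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We solve the inverse problem of time-dependent density functional theory on the torus for positive densities that are only $H^2$ in space. The potentials are then in $L^2$, so Coulomb systems with fixed point nuclei are covered. For data that are smooth in time, the potential-to-density map is shown to be a homeomorphism between open subsets of two explicit function spaces, and every density in the target space is attained for a short time. This settles two problems left open by Lauritsen, Lewin, and Oldenburg [arXiv:2611.22942]. We also prove that the restriction to short times cannot be removed: in three dimensions, the Kohn--Sham potential of a smooth, strictly positive density can blow up in finite time. The existence proof differentiates the equation in time rather than in space. The counterexample is built from a self-similar solution with constant density.
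\end{abstract}
\maketitle

\section{Introduction}
Time-dependent density functional theory (TDDFT) rests on the claim that, once the initial state is fixed, the external potential $V(t,x)$ acting on $N$ electrons and their density $\rho(t,x)$ determine each other. The classical arguments, of Runge and Gross \cite{RG84} for uniqueness and of van Leeuwen \cite{vL99} for existence, compare Taylor series in time. They do not apply to atoms and molecules, because Coulomb singularities destroy these series \cite{MTWB10,YMB12,FLLS16}.

The first rigorous solution of this inverse problem in the continuum is due to Lauritsen, Lewin, and Oldenburg, on the torus and for short times. They first treated densities that are analytic in space \cite{LLOa,LLOb}. In \cite[Thm.~2.6]{LLOc} they then showed that a positive density in $C^0_tH^4_x\cap C^1_tH^2_x\cap C^2_tL^2_x$ comes from a unique potential in $C^0_tH^2_x$, provided that the initial state is compatible with it, lies in $H^2$, and has two center-of-mass derivatives in $H^1$. These results allow Coulomb repulsion between the electrons, but they leave three questions open.
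\begin{enumerate}[1.]
\item Can one treat point nuclei? Their potential is not in $H^2$, and the cusps they create in the density are not in $H^4$ \cite[Rem.~2.7]{LLOc}.
\item Is there, outside the analytic class, a one-to-one map between a space of potentials and a space of densities? The density of a potential in $C^0_tH^2_x$ need not belong to the class above \cite[Rem.~2.10]{LLOc}.
\item Does the potential exist for as long as the density stays smooth and positive? Breakdown is known on finite lattices \cite{Baer08,CD26}, where the equation for the potential degenerates. In the continuum that equation is uniformly elliptic when $\rho>0$.
\end{enumerate}
We answer the first two questions positively, in Theorems~\ref{thm.main} and~\ref{thm.map}, and the third negatively, in Theorem~\ref{thm.blowup}. In particular we obtain Runge--Gross and van Leeuwen theorems for periodic Coulomb systems with fixed point nuclei and positive density (Corollary~\ref{cor.KS}).

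\medskip
\paragraph{\textbf{Plan of the paper.}} Section~\ref{sec.results} contains the statements and the ideas behind them. The positive results are proved in Section~\ref{sec.proof}, and the counterexample is constructed in Section~\ref{sec.blowup}.

\section{Main results}\label{sec.results}
Let $\Lambda=\R^D/\Z^D$ with $D\leq3$. Wavefunctions are antisymmetric elements of $L^2(\Lambda^N)$; Theorems~\ref{thm.main} and~\ref{thm.map} hold for symmetric ones as well. We study
\begin{equation}\label{eq.SE}
i\partial_t\Psi=\cH_{V(t)}\Psi,\qquad\Psi(0)=\Psi_0,\qquad \cH_V=-\sum_{j=1}^N\Delta_{x_j}+\cV+\cV_{ee},
\end{equation}
with $\norm{\Psi_0}_2=1$, $\cV=\sum_jV(x_j)$ and $\cV_{ee}=\sum_{j<k}V_{ee}(x_j-x_k)$. In the same way $\cA,\cU,\cW$ denote the $N$-body sums of one-body functions $A,U,W$. External potentials are real and normalized to have mean zero. The following assumption, which is that of \cite{LLOc}, is in force throughout.

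\begin{assumption}[Interaction]\label{ass.Vee}
The function $V_{ee}$ is real and even, and $V_{ee}^2\leq C(1-\Delta)$.
\end{assumption}

It implies $\norm{\cV_{ee}\Phi}_2\leq C\norm{\Phi}_{H^1}$. For $D=3$ it holds for the periodic Coulomb potential $G$. The potential $-\sum_mz_mG(x-R_m)$ of point nuclei belongs to $L^2(\Lambda)$.

\begin{definition}[Solutions and densities]\label{def.sol}
A \emph{solution} on a time interval $I$ is a pair $(\Psi,V)$ satisfying \eqref{eq.SE}, with $V\in C^0(I;L^2)$ and $\Psi\in C^0(I;H^2)\cap C^1(I;L^2)$. It is \emph{regular} if $\Psi$ is Lipschitz with values in $H^1$ and $V$ is Lipschitz for the norm
\[
\norm{W}_*=\sup_{0\neq f\in H^1}\frac{|\int Wf|}{\norm{f}_2^{1/2}\norm{f}_{H^1}^{1/2}},
\]
which lies between the $H^{-1}$- and $L^2$-norms. It is \emph{smooth} if $\Psi\in C^\infty(I;H^2)$ and $V\in C^\infty(I;L^2)$. The space of densities is
\[
\boxed{\cD=C^0([0,T];H^2)\cap C^2([0,T];H^1)\cap C^3([0,T];H^{-2}).}
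\]
\end{definition}

By conservation of the $L^2$-norm, $V$ determines $\Psi$. We write
\[
\rho_{\Phi_1,\Phi_2}(x)=N\int_{\Lambda^{N-1}}\overline{\Phi_1(x,X)}\,\Phi_2(x,X)\,\rd X,\qquad\rho_\Psi=\rho_{\Psi,\Psi},\qquad j_\Psi=2\Im\rho_{\Psi,\nabla\Psi},
\]
where derivatives inside $\rho_{\cdot,\cdot}$ act on $x$. Every solution obeys the force-balance equation \cite{vL99,LLOa} (see Lemma~\ref{lem.FB})
\begin{equation}\label{eq.FB}
\partial_t^2\rho_\Psi=-\Delta^2\rho_\Psi-2K_{\rho_\Psi}V+Q_\Psi,\qquad K_g=-\nabla\cdot g\nabla .
\end{equation}
Here $K_gV$ is defined by duality, and $Q_\Psi=Q_{\Psi,\Psi}$ is the distribution given by
\begin{multline*}
\int A\,Q_{\Phi_1,\Phi_2}=4\Re\sum_{\alpha,\beta}\int(\partial_\alpha\partial_\beta A)\,\rho_{\partial_\alpha\Phi_1,\partial_\beta\Phi_2}\\
+\Re\pscal{\cV_{ee}\Phi_1,\cG_A\Phi_2}+\Re\pscal{\cV_{ee}\Phi_2,\cG_A\Phi_1}
\end{multline*}
for real $A$, with $\cG_A=\sum_j(2\nabla A(x_j)\cdot\nabla_{x_j}+\Delta A(x_j))$. Given $\Psi_0$ and a positive target density $\rho$, the initial value of the potential must therefore be
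\begin{equation}\label{eq.V0}
V_0=\tfrac12K_{\rho(0)}^{-1}\big(Q_{\Psi_0}-\Delta^2\rho(0)-\partial_t^2\rho(0)\big).
\end{equation}
It belongs to $L^2$ if $\Psi_0\in H^2$ and $\rho\in\cD$, by Lemmas~\ref{lem.bilinear} and~\ref{lem.K}.

\begin{theorem}[The inverse problem with singular potentials]\label{thm.main}
Let $\Psi_0\in H^2$ and $\rho\in\cD$ satisfy
\begin{itemize}
\item normalization and positivity: $\int\rho(t)=N$ and $\rho>0$ on $[0,T]\times\Lambda$,
\item initial compatibility: $\rho(0)=\rho_{\Psi_0}$ and $\partial_t\rho(0)=-\nabla\cdot j_{\Psi_0}$,
\item the cusp condition: $\cH_{V_0}\Psi_0\in H^1$, with $V_0$ as in \eqref{eq.V0}.
\end{itemize}
Then there are $0<T'\leq T$ and a regular solution $(\Psi,V)$ on $[0,T']$ with $\rho_\Psi=\rho$.

Moreover, a regular solution with strictly positive density on any interval $[0,T'']$ is the only solution on that interval with the same initial state and the same density.
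\end{theorem}

\begin{remark}[The cusp condition]\label{rmk.cusp}
The last hypothesis says that $\partial_t\Psi(0)$ has finite energy, so it is necessary for a regular solution to exist. It is automatic if $\cH_U\Psi_0=E\Psi_0$ for some $U\in L^2$. Indeed, \eqref{eq.FB} then gives $2K_{\rho(0)}(V_0-U)=-\partial_t^2\rho(0)\in H^1$. Hence $V_0-U\in H^3$ by Lemma~\ref{lem.K}, and $\cH_{V_0}\Psi_0=(E+\cV_0-\cU)\Psi_0\in H^1$.
\end{remark}

\begin{remark}[Comparison with \cite{LLOc}]
We lower the spatial regularity of $\rho$ from $H^4$ to $H^2$, and that of $V$ from $H^2$ to $L^2$. The exponent for $\rho$ is optimal, since the density of any solution lies in $C^0_tH^2_x$. In exchange we need more regularity in time and the cusp condition, so Theorem~\ref{thm.main} does not formally contain \cite[Thm.~2.6]{LLOc}. The next two results show that the direct problem supplies what we need, even with point nuclei.
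\end{remark}

\begin{corollary}[Runge--Gross and Kohn--Sham with point nuclei]\label{cor.KS}
Let $U\in L^2$, let $\Psi_0$ be an eigenfunction of $\cH_U$ with $\rho_{\Psi_0}>0$, and let $W\in C^\infty([0,T]\times\Lambda)$. Then $U+W$ generates a regular solution, and its density $\rho$ belongs to $\cD$. As long as $\rho$ stays positive, no other solution starting from $\Psi_0$ has this density. Furthermore, there is a Slater determinant $\Phi_0$ such that, for a short time, $\rho$ is the density of a unique solution with $V_{ee}=0$ starting from $\Phi_0$.
\end{corollary}

To obtain an exact correspondence we use functions that are smooth in time. Call such a function \emph{flat} if it vanishes at the initial time together with all its time derivatives. Fix a smooth solution $(\Psi^{\rm ref},V^{\rm ref})$ on $[0,T]$ with $\rho_{\Psi_0}>0$. The main example is an eigenstate in a static potential $V^{\rm ref}\in L^2$. We give the affine spaces
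\begin{align*}
\sV_T&=\big\{V\in C^\infty([0,T];L^2):\ \textstyle\int V(t)=0,\ V-V^{\rm ref}\text{ is flat}\big\},\\
\sD_T&=\big\{\rho\in C^\infty([0,T];H^2):\ \textstyle\int\rho(t)=N,\ \rho-\rho_{\Psi^{\rm ref}}\text{ is flat}\big\}
\end{align*}
of real functions their Fréchet topologies.

\begin{theorem}[The one-to-one map]\label{thm.map}
In this setting the following holds.
\begin{enumerate}[(i)]
\item Every $V\in\sV_T$ generates a smooth solution, and its density $\rho[V]$ lies in $\sD_T$.
\item The set $\sV_T^+=\{V\in\sV_T:\rho[V]>0\}$ is open, and $V\mapsto\rho[V]$ is a homeomorphism from $\sV^+_T$ onto an open subset of $\sD_T$.
\item For every $\rho\in\sD_T$ there is $T'>0$ such that $\rho=\rho[V]$ on $[0,T']$ for a unique $V\in\sV^+_{T'}$.
\end{enumerate}
In particular, $V\mapsto\rho[V]$ is a bijection between the germs at $t=0$ of $\sV_T$ and of $\sD_T$.
\end{theorem}

\begin{remark}[Consequences for TDDFT]
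For an eigenstate, $\sV_T$ consists of all smoothly switched-on perturbations in $L^2$, and $\sD_T$ depends only on $\rho_{\Psi_0}$, not on $V_{ee}$. The time $T$ in (ii) is arbitrary. So all densities near $\rho_{\Psi_0}$ in $\sD_T$ are representable on the whole of $[0,T]$. If $\rho_{\Psi_0}$ is also the density of a non-interacting eigenstate in an $L^2$-potential, it follows that the Kohn--Sham potential on $[0,T]$ is a continuous function of the external one near $V^{\rm ref}$. Some condition such as flatness is needed for (i), see \cite{FLLS16}. The openness in (ii) contrasts with the meagreness of the set of densities in spaces of functions that are merely continuous in time \cite{Lam21}.
\end{remark}

One would like the image in (ii) to consist of all positive densities. This is false.

\begin{theorem}[Blow-up of the Kohn--Sham potential]\label{thm.blowup}
Let $D=3$, $N\geq4$ and $V_{ee}=0$. There are $T>0$, a Slater determinant $\Psi_0\in C^\infty(\Lambda^N)$, a strictly positive $\rho\in C^\infty([0,T]\times\Lambda)$, and a potential $V\in C^\infty([0,T)\times\Lambda)$ which produces the density $\rho$ on $[0,T)$, such that
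\[
\lim_{t\to T}\,(T-t)^{1/4}\norm{V(t)}_2\in(0,\infty).
\]
No solution on $[0,T]$ starting from $\Psi_0$ has density $\rho$. In particular one cannot take $T'=T$ in Theorem~\ref{thm.main}, in Theorem~\ref{thm.map}(iii), or in \cite[Thm.~2.6]{LLOc}.
\end{theorem}

\begin{remark}[What is not covered]
We do not treat moving point nuclei, densities with zeros, or the whole space $\R^3$. Positivity of $\rho_{\Psi_0}$ is a hypothesis; it is expected but not known for general Coulomb ground states, see \cite{LLOa}. We also do not decide whether blow-up occurs for $D\leq2$ or for $V_{ee}\neq0$.
\end{remark}

\subsection{Ideas of the proof}
In \cite{LLOa,LLOc} regularity is measured by the total momentum, which commutes with $\cV_{ee}$ but not with a nuclear potential. We use $\partial_t$, which commutes with both. Smooth solutions satisfy
\begin{equation}\label{eq.key}
\boxed{\frac{\rd}{\rd t}\pscal{\partial_t\Psi,\cH_V\partial_t\Psi}=3\int\partial_tV\,\rho_{\partial_t\Psi}-\int\partial_tV\,\partial_t^2\rho_\Psi.}
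\end{equation}
The second time derivative of $\Psi$ enters only through $\partial_t^2\rho_\Psi$, which is prescribed. As in \cite{LLOa}, we also regard $\Delta^2\rho_\Psi$ in \eqref{eq.FB} as known. That equation then bounds $\norm{\partial_tV}_*$ in terms of $\norm{\partial_t\Psi}_{H^1}$, and $\norm{\cdot}_*$ controls quadratic forms on $H^1$. So \eqref{eq.key} closes without any spatial derivative of $V$.

To build solutions we impose finitely many Fourier modes of the density constraint, using as many modes of the potential. This is a constrained dynamics of the kind studied on lattices in \cite{FT12,CDG26}. The wavefunction is not truncated, so its cusps and the identity \eqref{eq.key} survive.

Trading space derivatives for time derivatives is a classical device in boundary value problems. It is used in \cite{CW23} for Schrödinger maps. It is also used in \cite{Kim26} for the two-dimensional incompressible Schrödinger flow of \cite{CKPSW16}, which is the inverse problem for two non-interacting orbitals and a constant density.

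For Theorem~\ref{thm.blowup} we construct one $s$-orbital and three $p$-orbitals on $\R^3$ which evolve self-similarly and have constant total density. This reduces to an ordinary differential equation close to that for self-similar Schrödinger maps \cite{GSZ10}. We solve it by matching with a rescaled stationary solution that spirals around a singular one, a mechanism known from \cite{Biz00,CRS19}. A typical solution has a tail oscillating like $e^{i|x|^2/4t}$, which cannot be cut off smoothly. We remove this tail by tuning the relative phase of the orbitals. The transfer to the torus is then a linear problem, because we are free to choose $\rho$.

\section{Proof of Theorems \ref{thm.main} and \ref{thm.map}}\label{sec.proof}

\subsection{Preliminaries}

\begin{notation}[Derivatives and projections]
We write $f^{(j)}=\partial_t^jf$. For $2\pi\leq L\leq\infty$, let $\Pi_L$ be the projection of real functions on $\Lambda$ onto the Fourier modes $0<|p|\leq L$. We put $\nnorm{A}=\norm{A}_{H^2}^{1/2}\norm{A}_{H^3}^{1/2}$. The Agmon and Sobolev inequalities give
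\begin{equation}\label{eq.Agmon}
\norm{\nabla A}_\infty+\norm{\nabla^2A}_3\leq C\nnorm{A}.
\end{equation}
\end{notation}

\begin{lemma}[Bilinear bounds]\label{lem.bilinear}
For $s\in\{0,1,2\}$ we have
\begin{align}
\norm{\rho_{\Phi_1,\Phi_2}}_{H^s}&\leq C\norm{\Phi_1}_{H^s}\norm{\Phi_2}_{H^2},\label{eq.rho}\\
\norm{\rho_{\Phi_1,\Phi_2}}_{W^{1,4}}+\norm{Q_{\Phi_1,\Phi_2}}_{H^{-2}}&\leq C\norm{\Phi_1}_{H^{7/4}}\norm{\Phi_2}_{H^{7/4}},\label{eq.Q1}\\
\Big|\int A\,Q_{\Phi_1,\Phi_2}\Big|&\leq C\nnorm{A}\,\norm{\Phi_1}_{H^1}\norm{\Phi_2}_{H^2},\label{eq.Q2}\\
\norm{K_gA}_2&\leq C\min\big\{\norm{g}_{W^{1,4}}\norm{A}_{H^2},\ \norm{g}_{H^1}\nnorm{A}\big\},\label{eq.Kbound}\\
\norm{\cW\Phi}_2&\leq C\norm{W}_2\norm{\Phi}_{H^{7/4}},\label{eq.op}\\
|\pscal{\Phi_1,\cW\Phi_2}|&\leq C\norm{W}_*\norm{\Phi_1}_{H^1}\norm{\Phi_2}_{H^1}.\label{eq.form}
\end{align}
If $\norm{V}_2\leq R$, there is $\lambda=\lambda(R)$ such that, with constants depending only on $R$,
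\begin{equation}\label{eq.coercive}
\pscal{\Phi,(\cH_V+\lambda)\Phi}\simeq\norm{\Phi}_{H^1}^2,\qquad\norm{(\cH_V+\lambda)\Phi}_2\simeq\norm{\Phi}_{H^2}.
\end{equation}
\end{lemma}

\begin{proof}
By the Sobolev inequality in the first variable, $H^s(\Lambda^N)$ embeds in the space $L^p(\Lambda;L^2(\Lambda^{N-1}))$ for $(s,p)=(\frac34,4)$, $(1,6)$ and $(\frac74,\infty)$. With Hölder's inequality and \eqref{eq.Agmon}, this bounds $\norm{\cG_A\Phi}_2$ both by $C\norm{A}_{H^2}\norm{\Phi}_{H^{7/4}}$ and by $C\nnorm{A}\norm{\Phi}_{H^1}$. It also gives \eqref{eq.rho}--\eqref{eq.op}. In the kinetic part of $Q$ one uses the exponents $(2,4,4)$ for \eqref{eq.Q1} and $(3,2,6)$ for \eqref{eq.Q2}. By \eqref{eq.op} and Assumption~\ref{ass.Vee}, $\cV+\cV_{ee}$ is infinitesimally bounded relative to the Laplacian, uniformly for $\norm{V}_2\leq R$. This implies \eqref{eq.coercive}.

For \eqref{eq.form}, decompose $\Phi_i=\sum_{j\geq0}\Phi_i^j$ dyadically in the frequency of the first variable. Let $f=\rho_{\Phi_1^j,\Phi_2^k}$ with, say, $j\leq k$. Its frequencies are at most $C2^k$. By Bernstein's inequality,
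\[
\norm{f}_2^{1/2}\norm{f}_{H^1}^{1/2}\leq C2^{k/2}2^{3j/2}\norm{\Phi_1^j}_2\norm{\Phi_2^k}_2=C2^{-|j-k|/2}\big(2^j\norm{\Phi_1^j}_2\big)\big(2^k\norm{\Phi_2^k}_2\big).
\]
Since $\pscal{\Phi_1,\cW\Phi_2}=\int W\rho_{\Phi_1,\Phi_2}$, summing with Schur's test gives the claim.
\end{proof}

\begin{lemma}[Force balance]\label{lem.FB}
Every solution satisfies $\partial_t\rho_\Psi=-\nabla\cdot j_\Psi$ and \eqref{eq.FB}, when tested against a smooth function $A(x)$.
\end{lemma}

\begin{proof}
We have $[\cH_V,\cA]=-\cG_A$, so $\partial_t\int A\rho_\Psi=\pscal{\Psi,-i\cG_A\Psi}=\int\nabla A\cdot j_\Psi$. The operator $-i\cG_A$ is symmetric and of first order. Hence this function is $C^1$, with derivative $2\Re\pscal{\cH_V\Psi,\cG_A\Psi}$. Since $\Re(\overline\Psi\cG_A\Psi)=\sum_j\nabla_{x_j}\cdot(|\Psi|^2\nabla A(x_j))$, the external potential contributes $-2\int VK_{\rho_\Psi}A$. After integration by parts, the Laplacian contributes $-\int\rho_\Psi\Delta^2A$ and the first term of $Q_\Psi$. The interaction contributes the rest of $Q_\Psi$.
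\end{proof}

\begin{lemma}[Uniform invertibility of $K_g$]\label{lem.K}
Let $0<g\in H^2$, $L\leq\infty$ and $f\in\Ran\Pi_L$. There is a unique $A\in H^2\cap\Ran\Pi_L$ with $\Pi_LK_gA=f$, and
\[
\norm{A}_{H^2}\leq C_0\norm{f}_2,\qquad\norm{A}_{H^3}\leq C_1\norm{f}_{H^1}.
\]
Here $C_0$ depends only on bounds for $1/\min g$ and $\norm{g}_{W^{1,4}}$, and $C_1\geq C_0$ only on bounds for $1/\min g$ and $\norm{g}_{H^2}$. Consequently, for $W\in\Ran\Pi_L$,
\begin{equation}\label{eq.dual}
\norm{W}_2\leq C_0\sup_A\frac{|\int WK_gA|}{\norm{A}_{H^2}},\qquad\norm{W}_*\leq C_1\sup_A\frac{|\int WK_gA|}{\nnorm{A}},
\end{equation}
where $A\neq0$ ranges over $H^3\cap\Ran\Pi_L$.
\end{lemma}

\begin{proof}
Let $L<\infty$ and $c=\min g$. Testing with $A$ gives $\norm{A}_{H^1}\leq C\norm{f}_2$, and hence unique solvability. We write $K_gA=-g\Delta A-\nabla g\cdot\nabla A$ and test with $\Delta A$ and $\Delta^2A$, which lie in $\Ran\Pi_L$. This gives
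\begin{align*}
c\norm{\Delta A}_2&\leq\norm{f}_2+C\norm{\nabla g}_4\norm{A}_{H^1}^{1/4}\norm{A}_{H^2}^{3/4},\\
c\norm{\nabla\Delta A}_2&\leq\norm{\nabla f}_2+C\norm{g}_{H^2}\nnorm{A},
\end{align*}
and Young's inequality yields the bounds. The case $L=\infty$ follows by taking a weak limit. Finally, \eqref{eq.dual} follows from $\int Wf=\int WK_gA$.
\end{proof}

By duality, $K_g:L^2\to H^{-2}$ is an isomorphism on mean-zero elements, which justifies \eqref{eq.V0}. We note one more consequence. Suppose that $(\Psi,V)$ and $(\tilde\Psi,\tilde V)$ are bounded in $H^2\times L^2$, that both satisfy \eqref{eq.FB}, and that $\rho_\Psi\geq c>0$. With $\delta=\tilde\Psi-\Psi$ and $h=\rho_{\tilde\Psi}-\rho_\Psi$,
\[
2K_{\rho_\Psi}(\tilde V-V)=Q_{\delta,\Psi+\tilde\Psi}-\partial_t^2h-\Delta^2h-2K_h\tilde V .
\]
Hence, by Lemma~\ref{lem.bilinear} and \eqref{eq.dual},
\begin{align}
\norm{\tilde V-V}_2&\leq C\big(\norm{\delta}_{H^{7/4}}+\norm{h}_{H^2}+\norm{\partial_t^2h}_{H^{-2}}\big),\label{eq.diff2}\\
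\norm{\tilde V-V}_*&\leq C\big(\norm{\delta}_{H^1}+\norm{h}_{H^2}+\norm{\partial_t^2h}_{H^{-2}}\big).\label{eq.diff*}
\end{align}

We use Kato's theorem \cite{Kato53}, \cite[Ch.~5]{Pazy83} in the following form. Let $V\in C^1([0,T];L^2)$ and let $B(t)$ be a $C^1$ family of bounded operators on $L^2$. Then $\cH_{V(t)}+B(t)$ has a propagator which is bounded and strongly continuous on $L^2$ and on $H^2$, with bounds that are uniform on bounded sets of $V$ and $B$. For data in $H^2$ and a source in $C^0_tH^2+C^1_tL^2$, Duhamel's formula gives a solution in $C^0_tH^2\cap C^1_tL^2$.

\begin{lemma}[The linear equation]\label{lem.linear}
Let $V\in C^\infty([0,T];L^2)$, and let $F\in C^\infty([0,T];H^2)$ and $S\in C^\infty([0,T];L^2)$ be flat. The solution of $i\partial_t\Phi=\cH_V\Phi+F+S$ with $\Phi(0)=0$ lies in $C^\infty([0,T];H^2)$ and is flat. Uniformly for $V$ in bounded sets,
\begin{equation}\label{eq.linear}
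\sum_{j\leq k}\norm{\Phi^{(j)}(t)}_{H^2}\leq C_k\int_0^t\sum_{j\leq k}\big(\norm{F^{(j)}}_{H^2}+\norm{S^{(j+1)}}_2\big)\,\rd s .
\end{equation}
\end{lemma}

\begin{proof}
The resolvent $J(t)=(\cH_{V(t)}+\lambda)^{-1}:L^2\to H^2$ is smooth in $t$. The function $\Phi+JS$ solves the equation with source $F+\lambda JS+i\partial_t(JS)$. So Duhamel's formula gives \eqref{eq.linear} for $k=0$.

Suppose that $\Phi\in C_t^{k-1}H^2\cap C_t^kL^2$, with $\Phi^{(j)}(0)=0$ for $j\leq k$. This holds for $k=1$. Differentiating the equation $k-1$ times shows that $\Phi^{(k-1)}-iJ\Phi^{(k)}\in C^1_tH^2$. Differentiating once more, in $H^{-2}$, we get
\[
i\partial_t\Phi^{(k)}=\big(\cH_V+ik\cV^{(1)}J\big)\Phi^{(k)}+\tilde S,\qquad\tilde S\in C^1_tL^2,\quad\tilde S(0)=0 .
\]
The operator $\cV^{(1)}J$ is bounded on $L^2$ and smooth in $t$. By Kato's theorem this equation has a solution in $C^0_tH^2\cap C^1_tL^2$ that vanishes at $t=0$. It equals $\Phi^{(k)}$, by Duhamel's formula for $\cH_V$ and Grönwall's inequality in $L^2$. By induction, $\Phi$ is smooth and flat.

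Finally, apply the case $k=0$ of \eqref{eq.linear} to $\Phi^{(k)}$, counting $\sum_{j\geq1}\binom kj\cV^{(j)}\Phi^{(k-j)}$ as part of $S$. The time derivative of this term is bounded in $L^2$ by $C\sum_{j\leq k}\norm{\Phi^{(j)}}_{H^2}$, so Grönwall's inequality gives \eqref{eq.linear}.
\end{proof}

\subsection{Existence of truncated solutions}
We look for a potential $V=U+W$, where $U$ is given, in two settings at once.
\begin{enumerate}[(A)]
\item $\Psi_0$ and $\rho$ are as in Theorem~\ref{thm.main}, and $U(t)=V_0$ for all $t$.
\item $(\Psi_U,U)$ is a smooth solution on $[0,T]$ with $\rho_{\Psi_0}>0$. The density $\rho\in C^\infty([0,T];H^2)$ has integral $N$, and $\rho-\rho_{\Psi_U}$ is flat.
\end{enumerate}
In both settings the initial compatibility conditions hold and $U(0)=V_0$.

\begin{lemma}[Truncated solutions]\label{lem.truncated}
There are $\eta,c,C>0$ such that for every $L<\infty$ there is a solution $(\Psi,V)=(\Psi_L,U+W_L)$ on an interval $[0,T_L]$ with $W_L(0)=0$ and
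\begin{gather}
W_L(t)\in\Ran\Pi_L,\qquad\Pi_L\rho_\Psi=\Pi_L\rho,\label{eq.constraint}\\
\rho_\Psi\geq c,\qquad\norm{V}_2+\norm{\Psi}_{H^{7/4}}\leq C.\label{eq.basic}
\end{gather}
Either $T_L=T$ or $\norm{\Psi(T_L)-\Psi_0}_{H^{7/4}}=\eta$. In setting (A), $W_L$ is $C^1$ and $\Psi\in C^1_tH^1\cap C^2_tH^{-1}$. In setting (B), the solution is smooth and $W_L$ is flat.
\end{lemma}

\begin{proof}
Choose $\eta$ so that $\rho_\Psi\geq c>0$ on the ball $\norm{\Psi-\Psi_0}_{H^{7/4}}\leq2\eta$. On this ball define $W(t,\Psi)\in\Ran\Pi_L$ by
\begin{equation}\label{eq.WL}
2\Pi_LK_{\rho_\Psi}W(t,\Psi)=\Pi_L\big(Q_\Psi-\Delta^2\rho_\Psi-2K_{\rho_\Psi}U(t)-\partial_t^2\rho(t)\big).
\end{equation}
Then $W(0,\Psi_0)=0$. Multiply $W$ by a smooth cut-off function of $\norm{\Psi-\Psi_0}^2_{H^{7/4}}$ that equals one on the ball of radius $\eta$ and is supported inside the larger ball. The map $\Psi\mapsto\cW(t,\Psi)\Psi$ is now smooth on $H^2$. It grows at most linearly, and its derivatives are bounded on bounded sets. Hence the Picard iteration for
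\[
i\partial_t\Psi=\cH_{U(t)}\Psi+\cW(t,\Psi)\Psi,\qquad\Psi(0)=\Psi_0,
\]
converges in $C^0([0,T];H^2)$. Put $W_L(t)=W(t,\Psi(t))$. Let $T_L$ be the first time at which $\norm{\Psi-\Psi_0}_{H^{7/4}}=\eta$, or $T$ if there is none.

On $[0,T_L]$, \eqref{eq.FB} and \eqref{eq.WL} give $\partial_t^2\Pi_L(\rho_\Psi-\rho)=0$. With the initial compatibility this proves \eqref{eq.constraint}. We may therefore replace $\Delta^2\rho_\Psi$ by $\Delta^2\rho$ in \eqref{eq.WL}. Then \eqref{eq.Q1}, \eqref{eq.Kbound} and \eqref{eq.dual} bound $\norm{W_L}_2$ uniformly in $L$, which is \eqref{eq.basic}.

\smallskip
\noindent\underline{Setting (A):} The group $e^{-it\cH_U}$ is strongly continuous on
\begin{equation}\label{eq.Y}
Y=\{\Phi\in H^2:\cH_U\Phi\in H^1\}=D\big((\cH_U+\lambda)^{3/2}\big).
\end{equation}
For smooth $A$, the operator $\cA$ is bounded on $Y$, because $[\cH_U,\cA]=-\cG_A$ maps $H^2$ to $H^1$. Since $\Psi_0\in Y$, the Dyson series gives $\Psi\in C^0_tY\cap C^1_tH^1$. By \eqref{eq.rho}, \eqref{eq.Q2} and \eqref{eq.Kbound}, the coefficients of the finite linear system \eqref{eq.WL} are then $C^1$ in time. So $W_L$ is $C^1$, and the equation gives $\Psi\in C^2_tH^{-1}$.

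\smallskip
\noindent\underline{Setting (B):} Start the iteration at $\Psi_U$. By \eqref{eq.FB} for $\Psi_U$, the function $W(t,\Psi_U(t))$ is flat. By Lemma~\ref{lem.linear}, every iterate $\Psi_n$ is smooth and $\Psi_n-\Psi_U$ is flat. Suppose that the iterates are bounded in $C^{k-1}_tH^2$. The chain rule and \eqref{eq.linear} give
\[
\norm{\Psi_{n+1}^{(k)}(t)}_{H^2}\leq C+C\int_0^t\norm{\Psi_n^{(k)}}_{H^2}\,\rd s,
\]
so they are bounded in $C^k_tH^2$. Thus the limit is smooth, and $\Psi-\Psi_U$ and $W_L$ are flat.
\end{proof}

\subsection{Energy estimates}
In this subsection $(\Psi,V=U+W)$ is either the solution of Lemma~\ref{lem.truncated} or, in setting (B), any smooth solution with $W$ flat that satisfies \eqref{eq.constraint} for some $L\leq\infty$. We write $\varrho=\rho_\Psi$. For $m\geq1$ define
\begin{gather*}
F_m=\cU^{(m)}\Psi+\sum_{j=1}^{m-1}\binom mj\cV^{(j)}\Psi^{(m-j)},\\
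E_m=\pscal{\Psi^{(m)},(\cH_V+\lambda)\Psi^{(m)}}+2\Re\pscal{\Psi^{(m)},F_m},
\end{gather*}
with $\lambda$ as in \eqref{eq.coercive}. In setting (A) we only use $m=1$, and then $F_1=0$.

\begin{lemma}[Energy identity]\label{lem.identity}
We have
\begin{multline}\label{eq.identity}
\partial_tE_m=-\int W^{(m)}\rho^{(m+1)}+\sum_{j=1}^m\binom{m+1}j\pscal{\Psi^{(j)},\cW^{(m)}\Psi^{(m+1-j)}}\\
+\pscal{\Psi^{(m)},\cV^{(1)}\Psi^{(m)}}+2\Re\pscal{\Psi^{(m)},\partial_tF_m}+2\lambda\Im\pscal{\Psi^{(m)},\cW^{(m)}\Psi+F_m}.
\end{multline}
\end{lemma}

\begin{proof}
Differentiating \eqref{eq.SE} gives
\begin{equation}\label{eq.SEm}
i\Psi^{(m+1)}=\cH_V\Psi^{(m)}+\cW^{(m)}\Psi+F_m .
\end{equation}
It follows that $\lambda\partial_t\norm{\Psi^{(m)}}_2^2$ is the last term of \eqref{eq.identity}, and that
\begin{equation}\label{eq.identity2}
\partial_t\pscal{\Psi^{(m)},\cH_V\Psi^{(m)}}=\pscal{\Psi^{(m)},\cV^{(1)}\Psi^{(m)}}-2\Re\pscal{\Psi^{(m+1)},\cW^{(m)}\Psi+F_m}.
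\end{equation}
The term with $F_m$ cancels against part of the derivative of $2\Re\pscal{\Psi^{(m)},F_m}$. By \eqref{eq.constraint} and the Leibniz rule,
\begin{multline*}
\int W^{(m)}\rho^{(m+1)}=\int W^{(m)}\varrho^{(m+1)}\\
=2\Re\pscal{\Psi^{(m+1)},\cW^{(m)}\Psi}+\sum_{j=1}^m\binom{m+1}j\pscal{\Psi^{(j)},\cW^{(m)}\Psi^{(m+1-j)}}.
\end{multline*}
This eliminates $\Psi^{(m+1)}$ and proves \eqref{eq.identity}.

In setting (A) the brackets are pairings of $H^{-1}$ with $H^1$, and only \eqref{eq.identity2} needs justification. There $\Phi=\Psi^{(1)}$ solves $i\partial_t\Phi=\cH_U\Phi+S$, with $S=\cW\Phi+\cW^{(1)}\Psi\in C^0_tH^1$. So $e^{it\cH_U}\Phi\in C^1_tH^1$, and
\[
\partial_t\pscal{\Phi,\cH_U\Phi}=2\Re\pscal{-iS,\cH_U\Phi}=-2\Re\pscal{\partial_t\Phi,S}.
\]
Adding $\partial_t\pscal{\Phi,\cW\Phi}=\pscal{\Phi,\cW^{(1)}\Phi}+2\Re\pscal{\partial_t\Phi,\cW\Phi}$ gives \eqref{eq.identity2}.
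\end{proof}

\begin{lemma}[Energy estimates]\label{lem.energy}\leavevmode
\begin{enumerate}[(a)]
\item There are $T',C>0$, independent of $L$, such that the solutions of Lemma~\ref{lem.truncated} satisfy $T_L\geq T'$ and, on $[0,T']$,
\[
\norm{\Psi}_{H^2}+\norm{\partial_t\Psi}_{H^1}+\norm{\partial_tV}_*\leq C .
\]
\item In setting (B), suppose that $\varrho\geq1/R$ and $\norm{V}_2+\norm{\partial_t\Psi}_{H^1}\leq R$ on $[0,t_1]\subset[0,T]$. Then $\norm{\Psi^{(m)}}_{H^2}+\norm{V^{(m)}}_2\leq C_{m,R}$ on $[0,t_1]$ for every $m$. The constants are independent of $L\leq\infty$ and of $t_1$, and uniform for $\rho$ in bounded subsets of $C^\infty([0,T];H^2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Differentiating \eqref{eq.FB} $k$ times and using \eqref{eq.constraint}, we obtain
\begin{multline}\label{eq.FBk}
2\Pi_LK_\varrho W^{(k)}=\Pi_L\bigg(-\rho^{(k+2)}-\Delta^2\rho^{(k)}-2K_\varrho U^{(k)}\\
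-2\sum_{j=1}^k\binom kjK_{\varrho^{(j)}}V^{(k-j)}+\sum_{j=0}^k\binom kjQ_{\Psi^{(j)},\Psi^{(k-j)}}\bigg).
\end{multline}

\noindent\underline{Part (a):} Let $y=\norm{\Psi^{(1)}}_{H^1}$. By \eqref{eq.basic}, \eqref{eq.coercive} and \eqref{eq.SE} we have $\norm{\Psi}_{H^2}\leq C(1+y)$. Hence $\norm{\varrho}_{H^2}+\norm{\varrho^{(1)}}_{H^1}\leq C(1+y)^2$. We test \eqref{eq.FBk} for $k=1$ against $A$. The function $\phi(t)=\int\Delta\rho\,\Delta A$ satisfies $|\phi|\leq C\norm{A}_{H^2}$ and $|\phi''|\leq C\norm{A}_{H^3}$ on $[0,T]$, so $|\phi'|\leq C\nnorm{A}$ by Landau's inequality. The other terms are bounded using $\rho^{(3)}\in H^{-2}$, \eqref{eq.Q2} and \eqref{eq.Kbound}. Now \eqref{eq.dual} gives
\begin{equation}\label{eq.W1}
\norm{W^{(1)}}_*\leq\Theta(y),
\end{equation}
where $\Theta$ denotes a continuous increasing function independent of $L$. By \eqref{eq.identity} and \eqref{eq.form}, after enlarging $\Theta$,
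\[
\partial_tE_1\leq\Theta(y),\qquad E_1\geq cy^2-C .
\]
Since $W(0)=0$, the number $E_1(0)$ does not depend on $L$. So $y\leq C$ for $t\leq\min\{T_1,T_L\}$, with $T_1>0$ and $C$ independent of $L$. For such $t$, interpolation between $H^1$ and $H^2$ gives $\norm{\Psi(t)-\Psi_0}_{H^{7/4}}\leq Ct^{1/4}$. Thus $T_L$ is bounded below, and (a) follows.

\smallskip
\noindent\underline{Part (b):} We show by induction that
\[
X_m=\norm{\Psi^{(m)}}_{H^1}+\norm{V^{(m)}}_*+\norm{\Psi^{(m-1)}}_{H^2}+\norm{V^{(m-1)}}_2
\]
is bounded. For $m=1$ this is the argument leading to \eqref{eq.W1}. Let $m\geq2$ and assume that $X_1,\dots,X_{m-1}$ are bounded. Put $y=\norm{\Psi^{(m)}}_{H^1}$ and $z=\norm{\Psi^{(m-1)}}_{H^2}$.

First take $k=m-1$ in \eqref{eq.FBk}. The right side contains only $V^{(j)}$ with $j\leq m-2$, and $\Psi^{(m-1)}$ appears only in combination with $\Psi$. By \eqref{eq.Q1}, \eqref{eq.Kbound} and \eqref{eq.dual},
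\[
\norm{V^{(m-1)}}_2\leq C\big(1+\norm{\Psi^{(m-1)}}_{H^{7/4}}\big)\leq C(1+z^{3/4}).
\]
By \eqref{eq.SEm} at order $m-1$, \eqref{eq.op} and \eqref{eq.coercive}, we also have $z\leq C(1+y+\norm{V^{(m-1)}}_2)$. Therefore $z+\norm{V^{(m-1)}}_2\leq C(1+y)$.

Next take $k=m$. By \eqref{eq.rho}, $\norm{\varrho^{(j)}}_{H^1}\leq C$ for $j\leq m-1$, and $\norm{\varrho^{(m)}}_{H^1}\leq C(1+y+z)$. In each $Q$-term we put the factor with more time derivatives in $H^1$ and the other in $H^2$. Then \eqref{eq.Q2}, \eqref{eq.Kbound} and \eqref{eq.dual} give $\norm{V^{(m)}}_*\leq C(1+y)$. We have shown that $X_m\leq C(1+y)$.

Finally we estimate the trilinear terms in \eqref{eq.identity} by \eqref{eq.form}. Apart from derivatives of the given $U$, every factor carries at most $m$ time derivatives. Each term carries at most $2m+1<3m$ of them in total, so at most two of its factors are of top order. Hence $\partial_tE_m\leq C(1+y)^2$. Also $E_m\geq cy^2-C$, because $F_m$ is bounded in $H^{-1}$. The number $E_m(0)$ depends only on $\Psi_0$ and $U$, because $W$ is flat. Grönwall's inequality now bounds $y$, and hence $X_m$.
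\end{proof}

\subsection{Removing the truncation}

\begin{lemma}[Local existence]\label{lem.existence}
In both settings there is a regular solution $(\Psi,V)$ on $[0,T']$ with $\rho_\Psi=\rho$. In setting (B) it is smooth and $V-U$ is flat.
\end{lemma}

\begin{proof}
Let $V_L=U+W_L$. By \eqref{eq.basic}, Lemma~\ref{lem.energy}(a) and the Arzelà--Ascoli theorem, along a subsequence $\Psi_L\to\Psi$ in $C^0_tH^{7/4}$ and $V_L\to V$ in $C^0_tH^{-1}$. For each $t$ the convergence also holds weakly in $H^2\times L^2$. The limit is bounded in $H^2\times L^2$ and has the Lipschitz properties of Definition~\ref{def.sol}. By \eqref{eq.op}, $\cV_L\Psi_L\rightharpoonup\cV\Psi$ in $L^2$ for each $t$. So $\Psi$ solves \eqref{eq.SE}, with $\partial_t\Psi$ weakly continuous in $L^2$. As $\partial_t\Psi$ is bounded in $H^1$, it is strongly continuous in $L^2$.

From \eqref{eq.constraint} and $\int\rho_\Psi=N$ we get $\rho_\Psi=\rho$. By \eqref{eq.Q1} and \eqref{eq.Kbound} we can pass to the limit in \eqref{eq.WL}, so \eqref{eq.FB} holds at every time. Applying \eqref{eq.diff2} to the trajectory at two different times shows that $V\in C^0_tL^2$. Then $\cV\Psi\in C^0_tL^2$, and \eqref{eq.SE} gives $\Psi\in C^0_tH^2$.

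In setting (B), Lemma~\ref{lem.energy}(b) bounds all time derivatives of $(\Psi_L,V_L)$ in $H^2\times L^2$. So the limit is smooth, and the time derivatives of $W_L$ converge in $C^0_tH^{-1}$. Hence $V-U$ is flat.
\end{proof}

\subsection{Uniqueness and stability}

\begin{lemma}[Stability]\label{lem.stability}
Let $(\Psi,V)$ be a regular solution on $[0,T]$ with $\rho_\Psi>0$. Let $(\tilde\Psi,\tilde V)$ be any solution on $[0,t_1]\subset[0,T]$ with the same initial state. Put $h=\rho_{\tilde\Psi}-\rho_\Psi$ and
\[
\eps=\sup_{[0,t_1]}\big(\norm{h}_{H^2}+\norm{\partial_th}_{H^1}+\norm{\partial_t^2h}_{H^{-2}}\big).
\]
Then $\norm{\tilde\Psi-\Psi}_{H^1}\leq C\eps$ and $\norm{\tilde V-V}_2\leq C(\eps+\eps^{1/4})$ on $[0,t_1]$. The constant depends only on $(\Psi,V)$ and on a bound for $\norm{\tilde\Psi}_{H^2}+\norm{\tilde V}_2$.
\end{lemma}

\begin{proof}
Let $\delta=\tilde\Psi-\Psi$ and $W=\tilde V-V$, so that $i\partial_t\delta=\cH_V\delta+\cW\tilde\Psi$. We have $\rho_\delta\in C^0_tH^2\cap C^1_tL^2$, and $V$ is differentiable in $H^{-1}$ almost everywhere, with $\norm{\partial_tV}_*\leq C$. Hence $E=\pscal{\delta,(\cH_V+\lambda)\delta}$ is Lipschitz, and almost everywhere
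\[
\partial_tE=\int\partial_tV\,\rho_\delta-2\Re\pscal{\partial_t\delta,\cW\tilde\Psi}+2\lambda\Im\pscal{\delta,\cW\tilde\Psi}.
\]
Since $\partial_th=2\Re\rho_{\partial_t\delta,\tilde\Psi}+2\Re\rho_{\partial_t\Psi,\delta}$, the middle term equals
\[
-\int W\partial_th+2\Re\pscal{\partial_t\Psi,\cW\delta}.
\]
Only the time derivative of the regular solution remains, and it is bounded in $H^1$. By \eqref{eq.diff*}, $\norm{W}_*\leq C(\norm{\delta}_{H^1}+\eps)$. So \eqref{eq.form} gives $\partial_tE\leq C(E+\eps^2)$, and $E\leq C\eps^2$ by Grönwall's inequality. The bound on $\norm{W}_2$ follows from \eqref{eq.diff2} and interpolation.
\end{proof}

\subsection{Final steps}

\begin{proof}[Proof of Theorem~\ref{thm.main}]
Existence is Lemma~\ref{lem.existence} in setting (A). Uniqueness is Lemma~\ref{lem.stability} with $h=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.map}]
For $V\in\sV_T$, apply Lemma~\ref{lem.linear} with the flat source $S=(\cV-\cV^{\rm ref})\Psi^{\rm ref}$. Then $\Psi^{\rm ref}+\Phi$ is a smooth solution, and (i) follows from \eqref{eq.rho}. Applied to the difference of two solutions, \eqref{eq.linear} shows that $V\mapsto\rho[V]$ is continuous. So $\sV_T^+$ is open. The map is injective on $\sV_T^+$ by Lemma~\ref{lem.stability}. Together with Lemma~\ref{lem.existence} for $U=V^{\rm ref}$, this also gives (iii).

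It remains to prove the following: if $U\in\sV_T^+$ and $\rho_n\to\rho[U]$ in $\sD_T$, then for large $n$ we have $\rho_n=\rho[V_n]$ with $V_n\to U$ in $\sV_T$. We may assume that $\rho_n\geq c>0$. Let
\[
R=1+\max_{[0,T]}\big(\norm{U}_2+\norm{\partial_t\Psi_U}_{H^1}\big).
\]
Let $t_n$ be the supremum of the times $t\leq T$ for which $\rho_n$ is the density of a solution $(\Psi_n,V_n)$ on $[0,t]$ with $V_n\in\sV_t$ and $\norm{V_n}_2+\norm{\partial_t\Psi_n}_{H^1}\leq R$. By (iii), $t_n>0$. By Lemma~\ref{lem.energy}(b) with $L=\infty$, this solution extends smoothly to $[0,t_n]$, and each of its time derivatives is bounded in $H^2\times L^2$ uniformly in $n$.

By Lemma~\ref{lem.stability}, $(\Psi_n-\Psi_U,V_n-U)\to0$ in $H^1\times L^2$, uniformly on $[0,t_n]$. These differences are flat, so we may extend them by zero to $t<0$. The Landau--Kolmogorov interpolation inequalities on the half-line $(-\infty,t_n]$ show that all their time derivatives tend to zero in $H^1\times L^2$ too. Then \eqref{eq.SE} gives $\Psi_n-\Psi_U\to0$ in $H^2$, and a second interpolation gives the same for its time derivatives.

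In particular, $\norm{V_n}_2+\norm{\partial_t\Psi_n}_{H^1}\leq R-\frac12$ on $[0,t_n]$ for large $n$. Suppose that $t_n<T$. By Borel's lemma, extend $V_n$ to some $U_n\in\sV_T$. The function $\rho_n-\rho[U_n]$ vanishes on $[0,t_n]$, so it is flat at $t_n$. Lemma~\ref{lem.existence}, in setting (B) with initial time $t_n$ and reference potential $U_n$, continues the solution smoothly past $t_n$. This contradicts the definition of $t_n$. Hence $t_n=T$ and $V_n\to U$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor.KS}]
\underline{The interacting system:} Let $\cH_U\Psi_0=E\Psi_0$ and let $Y$ be as in \eqref{eq.Y}. As in Lemma~\ref{lem.truncated}, $\Psi\in C^0_tY\cap C^1_tH^1$. The derivative $\Psi^{(1)}$ solves the same equation with source $\cW^{(1)}\Psi\in C^0_tY$ and initial value $-i(E+\cW(0))\Psi_0\in Y$. Hence $\Psi\in C^1_tH^2\cap C^2_tH^1$, and the solution is regular. By \eqref{eq.rho}, $\rho\in C^0_tH^2\cap C^2_tH^1$. The same Hölder estimates give $j_\Psi\in C^2_tL^2$, so $\rho\in C^3_tH^{-1}$ by the continuity equation. Thus $\rho\in\cD$, and uniqueness follows from Theorem~\ref{thm.main}.

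\smallskip
\noindent\underline{The Slater determinant:} We use Harriman's orbitals \cite{Har81}. Let $g=\rho(0)$, and let $F(x^1)$ be a primitive of $N^{-1}\int g\,\rd x^2\cdots\rd x^D$. The functions
\[
\phi_k=\sqrt g\,v_k,\qquad v_k=N^{-1/2}e^{2\pi ikF+i\theta},\qquad k=1,\dots,N,
\]
are orthonormal for any real $\theta$. Their Slater determinant $\Phi_0$ has density $g$ and current $2g(\nabla\theta+\pi(N+1)\nabla F)$. Since $\nabla F\in H^2$, Lemma~\ref{lem.K} gives $\theta\in H^3$ such that $\nabla\cdot j_{\Phi_0}=-\partial_t\rho(0)$. Then $v_k\in H^3$.

Let $V_0$ be given by \eqref{eq.V0} for $\Phi_0$ and $V_{ee}=0$, and let $B=\Delta\sqrt g/\sqrt g\in L^2$. The function $\sqrt g$ is a stationary one-body solution in the potential $B$. Subtracting its force-balance equation gives
\[
2K_g(V_0-B)=4\sum_{\alpha,\beta,k}\partial_\alpha\partial_\beta\big(g\Re\overline{\partial_\alpha v_k}\,\partial_\beta v_k\big)-\partial_t^2\rho(0)\in L^2 .
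\]
So $V_0-B\in H^2$, and
\[
(-\Delta+V_0)\phi_k=(V_0-B)\phi_k-2\nabla\sqrt g\cdot\nabla v_k-\sqrt g\,\Delta v_k\in H^1 .
\]
The cusp condition holds, and Theorem~\ref{thm.main} applies on an interval where $\rho>0$.
\end{proof}

\section{Proof of Theorem \ref{thm.blowup}}\label{sec.blowup}
We place the singularity at $t=0$, work with $t>0$, and reverse time at the end.

\subsection{The profile}
Let $\vartheta=r\partial_r$. The ratio of the radial parts of the $s$- and $p$-orbitals will solve
\begin{equation}\label{eq.profile}
\vartheta^2w+\vartheta w+2w-\frac{ir^2}2(\vartheta w-2i\omega w)=\frac{2\overline w(\vartheta w)^2}{1+|w|^2}.
\end{equation}
This equation is invariant under multiplication of $w$ by a constant phase. We call a function of $r$ \emph{regular at infinity} if, for large $r$, it is a $C^\infty$ function of $r^{-2}$ up to and including $r^{-2}=0$.

\begin{lemma}[Profile without oscillating tail]\label{lem.profile}
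There are $\omega\geq0$, $a>0$ and a solution $w:(0,\infty)\to\bC$ of \eqref{eq.profile} with the following properties. Near $r=0$, the function $1/w=ar+O(r^3)$ is odd and real-analytic. The function $r^{-2i\omega}w$ is regular at infinity, with a non-zero limit.
\end{lemma}

\begin{proof}
We write $\mathbf w=(w,\vartheta w)$, $\mu=\sqrt7/2$ and $\sigma_\pm=-\frac12\pm i\mu$, so that $\sigma_\pm^2+\sigma_\pm+2=0$.

\smallskip
\noindent\underline{Step 1: The linear equation.} Drop the right side of \eqref{eq.profile}. The substitution $w=r^{\sigma_+}F(\zeta)$ with $\zeta=ir^2/4$ gives Kummer's equation
\[
\zeta F''+(\mathsf b-\zeta)F'-\mathsf aF=0,\qquad\mathsf a=-\tfrac14+i\big(\tfrac\mu2-\omega\big),\quad\mathsf b=1+i\mu .
\]
We obtain two solutions $w_\pm=r^{\sigma_\pm}(1+O(r^2))$, where the second factor is entire in $r^2$ and continuous in $\omega$. In terms of Kummer's function $\mathsf M$, Tricomi's solution is
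\[
\frac{\Gamma(1-\mathsf b)}{\Gamma(\mathsf a-\mathsf b+1)}\mathsf M(\mathsf a,\mathsf b,\zeta)+\frac{\Gamma(\mathsf b-1)}{\Gamma(\mathsf a)}\zeta^{1-\mathsf b}\mathsf M(\mathsf a-\mathsf b+1,2-\mathsf b,\zeta).
\]
At infinity it is asymptotic to $\zeta^{-\mathsf a}$ times a power series in $1/\zeta$ with constant term one, for $|\arg\zeta|<3\pi/2$ \cite[(13.2.42), (13.7.3)]{DLMF}. So there is a linear solution $w_\infty=A_+w_++A_-w_-$ such that $r^{-2i\omega}w_\infty$ has an expansion $1+O(r^{-2})$ in powers of $r^{-2}$, which may be differentiated. Both $A_\pm$ are non-zero. Since $|\zeta^{-i\mu}|=e^{\pi\mu/2}$,
\[
\frac{|A_-|}{|A_+|}=e^{\pi\mu/2}\,\frac{|\Gamma(-\frac14+i(\omega+\frac\mu2))|}{|\Gamma(-\frac14+i(\omega-\frac\mu2))|}.
\]
At $\omega=0$ this equals $e^{\pi\mu/2}$. Stirling's formula gives, as $s\to\infty$,
\[
\log|\Gamma(-\tfrac14+is)|=\tfrac12\log2\pi-\tfrac34\log s-\tfrac\pi2s+O(s^{-2}),
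\]
so $\log|A_-/A_+|=-3\mu/(4\omega)+O(\omega^{-2})$. We can thus fix $\omega_1>0$ with
\begin{equation}\label{eq.sign}
|A_-|>|A_+|\ \text{ at }\omega=0,\qquad|A_-|<|A_+|\ \text{ at }\omega=\omega_1 .
\end{equation}
All estimates below are uniform in $\omega\in[0,\omega_1]$.

\smallskip
\noindent\underline{Step 2: Solutions near infinity.} For $w=\eps r^{2i\omega}v$, equation \eqref{eq.profile} becomes
\begin{gather}
\vartheta^2v-\frac{ir^2}2\vartheta v=P(v,\vartheta v),\label{eq.outer}\\
P(v,p)=-(1+4i\omega)p-(2+2i\omega-4\omega^2)v+\frac{2\eps^2\overline v(p+2i\omega v)^2}{1+\eps^2|v|^2}.\nonumber
\end{gather}
We consider it for $0\leq\eps\leq1$. Since $-\frac{ir^2}2\vartheta r^{-2j}=ijr^{2-2j}$, there is a unique formal solution $1+\sum_{j\geq1}c_jr^{-2j}$, and the $c_j$ are continuous in $(\eps,\omega)$. Its truncation $v_K$ at $j=K$ solves \eqref{eq.outer} up to an error $e_K=O(r^{-2K})$ on the right side. We look for a solution $v=v_K+u$ with $u(r)=-\int_r^\infty q\,\rd s/s$ and
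\[
q(r)=-\int_r^\infty e^{i(r^2-s^2)/4}\big(P(v_K+u,\vartheta v_K+q)-P(v_K,\vartheta v_K)-e_K\big)(s)\,\frac{\rd s}s .
\]
Let $C_P$ be a Lipschitz constant for $P$ near $(1,0)$, and use the norm $\sup_{r\geq R}r^{2K-1}|q|$. For $R$ large, the right side has Lipschitz constant at most $2C_P/(2K-1)$ on the unit ball, and its norm at $q=0$ is $O(1/R)$. We fix $K$ large and then $R$ large. The contraction principle gives a solution $v$ on $[R,\infty)$ that depends continuously on $(\eps,\omega)$.

The solution built from any $K'>K$ lies in the same unit ball on a smaller half-line, so it equals $v$. Thus $v$ and $\vartheta v$ agree with the formal series to all orders. By \eqref{eq.outer}, each further derivative of the remainder costs at most a factor $r^2$. Hence $v$ is regular at infinity. For $\eps=0$, the same uniqueness gives $r^{2i\omega}v=w_\infty$.

We write the Cauchy data of $r^{2i\omega}v$ at $r=R$ as $\sum_\pm A_\pm(\eps,\omega)\mathbf w_\pm(R)$. By continuity there is $\eps_0>0$ such that $A_\pm(\eps,\omega)\neq0$ and \eqref{eq.sign} holds for all $\eps\in[0,\eps_0]$.

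\smallskip
\noindent\underline{Step 3: Solutions near the origin.} In terms of $z=1/w$ and $y=ar$, equation \eqref{eq.profile} reads
\[
z''+\frac2yz'-\frac2{y^2}z=\frac{2\overline z(z')^2}{1+|z|^2}+a^{-2}\Big(\frac{iy}2z'-\omega z\Big).
\]
The left side maps $y^{2k+1}$ to $2k(2k+3)y^{2k-1}$. So the contraction principle applies in the space of odd power series whose derivative converges absolutely on a small interval. It gives a solution $z=y+O(y^3)$ that is continuous in $(a^{-2},\omega)\in[0,1]\times[0,\omega_1]$. Let $w_a(r)$ be the corresponding maximal solution of \eqref{eq.profile}.

For $a^{-2}=0$ the solution is real. With $z=\tan(\theta/2)$ and $\vartheta=y\partial_y$ it obeys the damped pendulum equation $\vartheta^2\theta+\vartheta\theta=2\sin\theta$. The energy $\frac12(\vartheta\theta)^2+2\cos\theta$ decreases strictly from the value $2$. So $\theta$ stays in $(0,2\pi)$ and converges to the sink $\pi$. Therefore $w_{\rm st}=\cot(\theta/2)$ exists for all $y>0$, and $\mathbf w_{\rm st}$ decays like a power of $y$. Write
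\[
\mathbf w_{\rm st}(y)=\sum_\pm b_\pm(y)\,y^{\sigma_\pm}(1,\sigma_\pm),\qquad b_-=\overline{b_+}\neq0 .
\]
Variation of constants gives $|\vartheta b_+|\leq C|\mathbf w_{\rm st}|^2|b_+|$. Hence $b_+(y)$ has a limit $b\neq0$ as $y\to\infty$.

For finite $a$, write $\mathbf w_a(r)=a^{-1/2}\sum_\pm\beta_\pm(r)\mathbf w_\pm(r)$. The matrix $r^{1/2}(\mathbf w_+,\mathbf w_-)$ and its inverse are bounded on $(0,R]$. So variation of constants gives
\begin{equation}\label{eq.beta}
|\vartheta\beta|\leq C(ar)^{-1}|\beta|^3\qquad\text{for }r\leq R .
\end{equation}
Fix a large $y_0$. By continuous dependence, $\mathbf w_a(y_0/a)\to\mathbf w_{\rm st}(y_0)$ as $a\to\infty$. This means that $\beta_\pm(y_0/a)=a^{\pm i\mu}b_\pm(y_0)+o(1)$. By \eqref{eq.beta} and a continuity argument, $w_a$ exists up to $r=R$ for large $a$, and $|\beta(R)-\beta(y_0/a)|\leq C/y_0$. As $y_0$ is arbitrary,
\begin{equation}\label{eq.inner}
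\beta_+(R)=ba^{i\mu}+o(1),\qquad\beta_-(R)=\overline ba^{-i\mu}+o(1)\qquad\text{as }a\to\infty .
\end{equation}
For large $a$ these coefficients are continuous in $(a,\omega)$.

\smallskip
\noindent\underline{Step 4: Matching.} The solutions of Steps 2 and 3 have the same Cauchy data at $R$, up to a constant phase, if
\[
\eps|A_+|=a^{-1/2}|\beta_+(R)|\qquad\text{and}\qquad\frac{A_-\,\beta_+(R)}{A_+\,\beta_-(R)}=1 .
\]
Let $\ell(\eps,\omega,a)$ be a continuous logarithm of the last fraction, for $\eps\in[0,\eps_0]$, $\omega\in[0,\omega_1]$ and $a$ large. By \eqref{eq.inner},
\[
\Re\ell=\log|A_-/A_+|+o(1),\qquad\Im\ell=2\mu\log a+O(1).
\]
Choose $a_1$ large, then an integer $k$ large, and then $a_2>a_1$ large. On the box $[0,\eps_0]\times[0,\omega_1]\times[a_1,a_2]$ consider the three continuous functions
\[
\eps|A_+|-a^{-1/2}|\beta_+(R)|,\qquad-\Re\ell,\qquad\Im\ell-2\pi k .
\]
The $j$-th function is negative where the $j$-th coordinate is minimal and positive where it is maximal; for $j=2$ this is \eqref{eq.sign}. By the Poincaré--Miranda theorem they have a common zero, at which necessarily $\eps>0$. The two solutions then join to form the required $w$.
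\end{proof}

\begin{lemma}[Self-similar orbitals]\label{lem.selfsimilar}
On $([0,\infty)\times\R^3)\setminus\{(0,0)\}$ there are smooth functions $\varphi$, with values in $\bC^4$, and $V^{\rm ss}$, with values in $\R$, such that
\[
i\partial_t\varphi=(-\Delta+V^{\rm ss})\varphi,\qquad|\varphi|=1,\qquad\varphi_1(0,x)\neq0 .
\]
Moreover $V^{\rm ss}(t,x)=t^{-1}S(|x|/\sqrt t)$ with $S(0)\neq0$ and $|S(r)|\leq C(1+r)^{-2}$. For $t\leq1$, each derivative of $\varphi$ and $V^{\rm ss}$ is bounded by a power of $1/t$.
\end{lemma}

\begin{proof}
Let $w$ be as in Lemma~\ref{lem.profile} and let $\eps=\lim_{r\to\infty}|w|$. Let $g$ solve $g'/g=-\overline ww'/(1+|w|^2)$ and put $f=wg$. Then $\overline ff'+\overline gg'=0$, and we can normalize so that $|f|^2+|g|^2=1$. Near $r=0$ we have $g=zf$ and $f'/f=-\overline zz'/(1+|z|^2)$, where $z=1/w$. So $f$ is even and $g$ is odd, and both are real-analytic there.

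Put $\alpha_1=-\omega\eps^2/(1+\eps^2)$ and $\alpha_0=\alpha_1+\omega\geq0$. The function $\vartheta g/g$ is regular at infinity, with limit $2i\alpha_1$. Hence $r^{-2i\alpha_1}g$ and $r^{-2i\alpha_0}f$ are regular at infinity, with non-zero limits. With $r=|x|/\sqrt t$, define
\[
\varphi(t,x)=\Big(t^{i\alpha_0}f(r),\ t^{i\alpha_1}g(r)\frac x{|x|}\Big).
\]
This is smooth for $t>0$. Since $t^{i\alpha}r^{2i\alpha}=|x|^{2i\alpha}$ and $r^{-2}=t/|x|^2$, it is also smooth up to $t=0$ for $x\neq0$.

Let $\mathcal L=\partial_r^2+(\frac2r-\frac{ir}2)\partial_r$. The Schrödinger equation for $\varphi$ amounts to
\[
\mathcal Lf=(S+\alpha_0)f,\qquad\mathcal Lg-2r^{-2}g=(S+\alpha_1)g .
\]
We define $S$ by the second equation. The first is then equivalent to \eqref{eq.profile}. Multiply the two equations by $\overline f$ and $\overline g$, add them, and use $\overline ff'+\overline gg'=0$ and its derivative. This gives
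\[
S=-|f'|^2-|g'|^2-2r^{-2}|g|^2-\alpha_0|f|^2-\alpha_1|g|^2 .
\]
So $S$ is real and $S(0)=-3a^2-\alpha_0<0$. The potential $V^{\rm ss}=\overline\varphi\cdot(i\partial_t+\Delta)\varphi$ is smooth wherever $\varphi$ is. The remaining bounds follow from homogeneity under $(t,x)\mapsto(s^2t,sx)$.
\end{proof}

\subsection{Final steps}

\begin{proof}[Proof of Theorem~\ref{thm.blowup}]
We add $N-4$ zero components to $\varphi$ and identify $\Lambda$ with $[-\frac12,\frac12)^3$.

\smallskip
\noindent\underline{The orbitals at the singular time:} Let $B$ be the ball $|x|<\frac14$. After multiplying $\varphi$ by a phase, the radial function $\varphi_1(0,\cdot)$ is positive on $\partial B$. Choose a smooth cut-off $0\leq\chi\leq1$ that equals one on $B$ and is supported so close to $B$ that $\Re\varphi_1(0,\cdot)>0$ on $\supp\chi\setminus B$. With $\mathbf e=(1,\dots,1)$, the vector $\psi=\chi\varphi(0,\cdot)+(1-\chi)\mathbf e$ has no zeros.

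Choose $\xi=(\xi_1,\dots,\xi_N)$ with smooth real components of mean zero and $L^2$-norm one, whose supports are disjoint from each other and from $\supp\chi$. For small $\kappa>0$ set
\[
\phi^0=\kappa\psi+M\xi,\qquad M=\Big(1-\kappa^2\int\psi\psi^*\Big)^{1/2}.
\]
Then $\int\phi^0(\phi^0)^*=1$, so the components of $\phi^0$ are orthonormal. The matrix $M$ is close to the identity, so none of its columns is parallel to $\mathbf e$. Hence $|\phi^0|^2$ is strictly positive. It is smooth on $\Lambda$ and equals $\kappa^2$ on $B$.

\smallskip
\noindent\underline{An approximate solution:} Let $V=\chi V^{\rm ss}$. On $\Lambda\setminus\{0\}$, the equation $i\partial_t\phi=(-\Delta+V)\phi$ and the condition $\phi(0)=\phi^0$ determine a formal Taylor series in $t$ with smooth coefficients. On $B\setminus\{0\}$ this is the Taylor series of $\kappa\varphi$. By Borel's lemma there is $\gamma\in C^\infty([0,1]\times\Lambda)$, vanishing for $x\in B$, such that $\phi^{\rm app}=\kappa\chi\varphi+\gamma$ has this Taylor series. The error
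\[
e=(i\partial_t+\Delta-V)\phi^{\rm app}
\]
vanishes for $x\in B$. It is smooth on $[0,1]\times\Lambda$ and flat at $t=0$. The function $|\phi^{\rm app}|^2$ equals $\kappa^2$ for $x\in B$, so it too is smooth on $[0,1]\times\Lambda$.

\smallskip
\noindent\underline{An exact solution:} For $\tau>0$ let $u_\tau$ solve $(i\partial_t+\Delta-V)u_\tau=-e$ on $[\tau,1]$ with $u_\tau(\tau)=0$. Since $V$ is real, $\partial_t\norm{u_\tau}_2\leq\norm{e}_2$. For $k\geq1$, with the norm $\norm{u}_{H^k}^2=\sum_{|\alpha|\leq k}\norm{\partial^\alpha u}_2^2$, we have likewise
\[
\partial_t\norm{u_\tau}_{H^k}\leq C_kt^{-C_k}\norm{u_\tau}_{H^{k-1}}+\norm{e}_{H^k}.
\]
By induction on $k$, $\norm{u_\tau(t)}_{H^k}\leq C_{k,m}t^m$ for all $k$ and $m$, uniformly in $\tau$. By unitarity $u_\tau$ converges in $L^2$ as $\tau\to0$. The limit $u$ solves the same equation on $(0,1]$ and obeys the same bounds. By the equation, so do its time derivatives.

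Thus $\phi=\phi^{\rm app}+u$ is a smooth solution of $i\partial_t\phi=(-\Delta+V)\phi$ on $(0,1]\times\Lambda$. It tends to $\phi^0$ in $L^2$ as $t\to0$, so its components are orthonormal. Derivatives of $\phi^{\rm app}$ grow at most like powers of $1/t$, while those of $u$ vanish to infinite order. Therefore
\[
|\phi|^2=|\phi^{\rm app}|^2+2\Re\overline{\phi^{\rm app}}\cdot u+|u|^2
\]
extends smoothly to $[0,1]\times\Lambda$. It is strictly positive on $[0,T]\times\Lambda$ for some $T>0$.

\smallskip
\noindent\underline{Conclusion:} Since $|V|\leq C|x|^{-2}$, the mean of $V(t)$ is bounded. By scaling,
\[
t^{1/2}\norm{V(t)}_2^2\to\int_{\R^3}S(|y|)^2\,\rd y\in(0,\infty)\qquad\text{as }t\to0 .
\]
We subtract the mean of $V$, which changes $\phi$ only by a time-dependent phase. Let $\Psi(t)$ be the Slater determinant of the orbitals $\overline{\phi(T-t)}$. It solves \eqref{eq.SE} on $[0,T)$ in the potential $V(T-t)$. Its density $\rho(t)=|\phi(T-t)|^2$ is smooth and positive on $[0,T]\times\Lambda$.

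By Lemma~\ref{lem.stability}, any solution on $[0,T]$ with the same initial state and density agrees with this one on $[0,T']$ for every $T'<T$. Its potential would be unbounded in $L^2$, which is impossible.
\end{proof}

\end{document}
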